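\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lessapprox}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{From Point Ions to the Kinetic Isothermal Euler System\\ and its Lenard--Balescu Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ point ions on the two dimensional torus, which repel each other through the exact Coulomb force and are screened by thermalised electrons. There is no regularisation and no noise, and the Debye length $\e$ may vanish like a small negative power of $N$. We prove three results. First, the ions follow any smooth solution of the kinetic isothermal Euler (KIE) system for as long as it is Penrose stable. Secondly, their fluctuations are Gaussian and obey the linearised KIE system. Thirdly, on a time interval independent of $N$, the mean deviation from collisionless dynamics is of order $1/(N\e^3)$ and is given by the spatially inhomogeneous Lenard--Balescu collision operator, with its dynamical screening. The relative entropy of the $N$-particle law grows at the rate given by the corresponding $H$-theorem.
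\end{abstract}

\section{Introduction}

In a plasma, a ball whose radius is the Debye length contains very many particles, and is nevertheless very small on the scale of observation. Kinetic theory describes such a medium by an expansion. To leading order, the particles move in a smooth field which is fixed by local neutrality. At the next order they collide, through a force which is screened by all the other particles. In this article we prove both statements, starting from Newton's equations, for the ions of a two dimensional plasma.

We work on $\T^2=\R^2/\mathbb Z^2$. Let $G$ be the Green function, $\Delta G=\delta_0-1$, and let $K=\nabla G$. Near the origin, $K$ is the sum of $x/(2\pi|x|^2)$ and a smooth function. The electrons are thermalised, so their density in a potential $U$ is $e^U$. The ions $Z_i=(X_i,V_i)$, $1\le i\le N$, are point charges:
\begin{equation}\label{ODE}
\begin{cases}
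\dot X_i=V_i,\\[2pt]
\dot V_i=\dfrac{1}{N\e^2}\sum_{j\ne i}K(X_i-X_j)-\dfrac1{\e^2}K*e^{U_N}(X_i),\\[6pt]
\e^2\Delta U_N=e^{U_N}-\rho_N,\qquad \rho_N=\frac1N\sum_i\delta_{X_i}.
\end{cases}
\end{equation}
Here $\e$ is the Debye length. Two is the highest dimension in which this model exists, since $e^{c/|x|}$ is not locally integrable in $\R^3$.

Write $\mu_N=\frac1N\sum_i\delta_{Z_i}$ and $\rho_f=\int f\di v$. The formal limit of $\mu_N$ as $N\to\infty$ solves the \emph{Vlasov--Poisson system with massless electrons}
\begin{equation}\label{VPME}
(VPME)_\e:\qquad \partial_tf_\e+v\cdot\nabla_xf_\e-\nabla U_\e\cdot\nabla_vf_\e=0,\qquad \e^2\Delta U_\e=e^{U_\e}-\rho_{f_\e}.
\end{equation}
Letting $\e\to0$ leads to the \emph{kinetic isothermal Euler} system
\begin{equation}\label{KIE}
(KIE):\qquad \partial_tg+v\cdot\nabla_xg-\nabla U\cdot\nabla_vg=0,\qquad U=\log\rho_g .
\end{equation}

\paragraph{The quasineutral limit}
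One unit of time in \eqref{VPME} contains about $1/\e$ plasma periods, so the limit $\e\to0$ is a long time problem. It holds for analytic data, by the method of Grenier \cite{Gr}, and for extremely small rough perturbations of such data \cite{HKI,GPI,GPI23}. Near unstable profiles it fails in Sobolev spaces \cite{HKH}. Han-Kwan and Rousset \cite{HKR} proved it in Sobolev spaces under a pointwise Penrose condition, for the model in which $e^U$ is replaced by $1+U$.

\paragraph{The mean field limit}
For fixed $\e$, the difficulty is the singularity of $K$. The classical results \cite{BH,Do} concern Lipschitz forces. The Coulomb force was long accessible only with a cutoff depending on $N$: see \cite{LP,FHP} and, for ions, \cite{GPI,GP}. For the classical Vlasov--Poisson system the cutoff has recently been removed. Duerinckx and Jabin \cite{DJ}, building on \cite{BDJ}, treat dimension two and identify the fluctuations. He and Lin \cite{HL} treat dimension three on a short time interval.

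\paragraph{The combined limit}
Griffin-Pickering and Iacobelli \cite{GPI} derived KIE from a regularised version of \eqref{ODE}, in dimensions two and three. Their ions are extended charges, their data are close to analytic, and their scaling requires $\e\ge C(\log\log\log N)^{-1/2}$. Arguments based on Gr\"onwall's inequality for trajectories lose at least a factor $e^{1/\e}$, so they cannot go beyond a logarithmic scaling. Power laws are known for \emph{monokinetic} data, where the limit is a fluid equation and a modulated energy is available \cite{Se,HKI21,Ro}. Algebraically long times are known for smooth forces near stable equilibria \cite{CR}. Neither covers a warm, inhomogeneous Coulomb plasma. The proof in \cite{DJ} uses compactness and gives no control of the dependence on $\e$.

\paragraph{Collisions}
The collision operator of a weakly coupled plasma was found by Lenard \cite{Le} and Balescu \cite{Ba}. It has been obtained from Newton's equations as a first correction to the mean field by Duerinckx \cite{Du} and by Duerinckx and Saint-Raymond \cite{DSR}. These works concern smooth potentials and spatially homogeneous states.

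\medskip
Here we derive KIE from the unregularised system \eqref{ODE} with $\e\ge N^{-\gamma}$. We then show that, on average and to first order, the ions obey
\[
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=\frac1{N\e^3}\,Q(f),
\]
where $Q$ is the Lenard--Balescu operator, acting locally in $t$ and $x$.

\section{Structure of the paper and main results}

After some definitions, we state the combined limit in Theorem \ref{thm:KIE}, the central limit theorem in Theorem \ref{thm:CLT} and the collisional correction in Theorem \ref{thm:LB}.

Section \ref{sec:field} studies the Poisson--Boltzmann equation with point sources. Sections \ref{sec:lin} and \ref{sec:QN} give linear estimates which are uniform in $\e$. Their two main tools, the straightening of characteristics and Lemma \ref{lem:T}, are due to Han-Kwan and Rousset \cite{HKR}.

The particles are studied in Sections \ref{sec:comp}--\ref{sec:proof}. We never compare their trajectories with characteristics. Instead we propagate two bounds together: an upper bound on the $N$-particle density, which is a pointwise form of the relative entropy method \cite{JW}, and a bound on the long waves. The first controls the nonlinear terms, and linear stability then improves the second. The second in turn shows that the density grows more slowly than was assumed.

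Close encounters are treated in Section \ref{sec:close} by a virial inequality for small groups of ions and by correctors built on free flight. Keeping the exact forces inside small groups, and using repulsion there, is also a feature of \cite{HL}. Multipliers of the type used go back to \cite{LiP} and appear in \cite{NN}. Averaging along trajectories is exploited, in other forms, in \cite{DJ,NN}. Section \ref{sec:LB} computes the collision term by justifying Rostoker's superposition of dressed particles \cite{Ros}.

\subsection{Preliminary definitions}

\paragraph{Function spaces:}
Let $\la v\ra=(1+|v|^2)^{1/2}$. For functions on $\T^2\times\R^2$ and integers $s\ge0$, set
\[
\|h\|_s=\max_{|\alpha|\le s}\ \sup\ \la v\ra^{s+4}|\partial^\alpha h|,\qquad
\|\varphi\|_{(s)}=\max_{|\alpha|\le s}\ \sup\ \la v\ra^{-2}|\partial^\alpha\varphi| .
\]
The first family of norms defines the Schwartz class $\mc S$. The second defines the class $\mc T$ of test functions. Fourier indices on $\T^2$ range over $2\pi\mathbb Z^2$. We write $\|u\|_{H^\sigma_\e}=\|(1-\e^2\Delta)^{\sigma/2}u\|_{L^2}$, and $W_1$ is the Wasserstein distance of order one.

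\paragraph{Stable solutions:}
Let $\hat g$ be the Fourier transform of $g$ in $v$. For $\operatorname{Re}\lambda\ge0$ and $|e|=1$, put
\[
\mc L(t,x,\lambda,e)=\int_0^\infty \exp(-\lambda s)\,s\,\hat g(t,x,se)\di s .
\]

\begin{defi}\label{def:stable}
A solution $g\in C([0,T];\mc S)$ of \eqref{KIE} with unit mass is \emph{stable} if
\begin{enumerate}[(i)]
\item its initial datum satisfies $0<g_0\le Ce^{-c|v|}$ and $\log g_0\in\mc T$;
\item (Penrose condition) $\mc L(t,x,\lambda,e)\notin(-\infty,-\rho_g(t,x)]$ for all $t,x,\lambda,e$.
\end{enumerate}
\end{defi}

The function $\mc L$ is continuous and tends to zero uniformly as $|\lambda|\to\infty$. Hence (ii) gives
\begin{equation}\label{Penrose}
|y+\rho_g+\mc L|\ge c(1+y)\qquad\text{for all }y\ge0 .
\end{equation}
Condition (ii) is open, and it holds for every local Maxwellian. For example, take a local Maxwellian whose density, velocity and temperature are analytic, the density being close to $1$. Grenier's method, in the form used in \cite{HKI,GPI}, gives a local solution of \eqref{KIE} with an analytic field, and this solution is stable for some $T>0$. Analyticity plays no role below.

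\paragraph{The dual equation:}
Given $t\le T$ and $\varphi\in\mc T$, we denote by $\phi^{t,\varphi}\in C([0,t];\mc T)$ the solution of
\begin{equation}\label{dual0}
\partial_s\phi+v\cdot\nabla_x\phi-\nabla U\cdot\nabla_v\phi+\frac1{\rho_g}\dv_x\int g\nabla_v\phi\di v=0,\qquad\phi(t)=\varphi .
\end{equation}
This is the adjoint of the linearised KIE system. It is solved in Lemma \ref{lem:dual}.

\paragraph{The collision operator:}
For $\xi\ne0$ and $e=\xi/|\xi|$, define the dispersion function
\[
\mc D(t,x,\xi,v)=|\xi|^2+\rho_g(t,x)+\mc L(t,x,-ie\cdot v,e).
\]
Omitting $(t,x)$ from the notation, the Lenard--Balescu operator is
\begin{gather*}
Q(g)(v)=\dv_v\int_{\R^2}B(v,w)\big(g(w)\nabla g(v)-g(v)\nabla g(w)\big)\di w,\\
B(v,w)=\frac1{4\pi}\int_{\R^2}\frac{\xi\otimes\xi\ \delta(\xi\cdot(v-w))}{|\mc D(\xi,v)|^2}\di\xi .
\end{gather*}
By \eqref{Penrose}, $|B|\le C/|v-w|$, so no cutoff in $\xi$ is needed. Since $B(v,w)=B(w,v)$,
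\begin{equation}\label{Qweak}
\la Q(g),\phi\ra=\iiint\big(\nabla_v\phi(v)-\nabla_v\phi(w)\big)\cdot B(v,w)\nabla g(w)\,g(v)\di w\di v\di x .
\end{equation}

\paragraph{Notation:}
Constants $C,c>0$ may depend on $g$, but not on $N$ or $\e$, and $N$ is always large. In the proofs we set
\[
\Gamma=\frac1{2\pi N\e^2},\qquad\Lambda=N^\kappa,\qquad\delta_N=\sqrt{\Lambda/N}.
\]
The small exponent $\kappa$ is fixed in \eqref{params}, where we also ensure that $\e^{-10}\le\Lambda$. We write $a\ls b$ if $a\le\Lambda^pb$ for large $N$, with a \emph{numerical} exponent $p$.

\subsection{Combined mean field and quasineutral limit}

From now on $g$ is a stable solution on $[0,T]$, and $f_\e$ is the solution of \eqref{VPME} with $f_\e(0)=g_0$. The initial states $Z_i(0)$ are independent with law $g_0$.

\begin{thm}[From point ions to KIE]\label{thm:KIE}
There are $\gamma,C>0$, depending only on $g$, with the following property. Assume that
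\begin{equation}\label{scaling}
\e=\e(N)\to0,\qquad\e\ge N^{-\gamma}.
\end{equation}
For large $N$ there is an event $\mc G_N$, of probability at least $1-\exp(-N^\gamma)$, on which the solution of \eqref{ODE} exists on $[0,T]$ and
\[
\sup_{t\in[0,T]}W_1(\mu_N(t),g(t))\le C\big(\e^2+N^{-1/4}\big).
\]
Let $F_N(t)$ be the density of $(Z_i(t))_{i\le N}$ conditional on $\mc G_N$. Its marginals satisfy
\[
\sup_{t\in[0,T]}\|F_{N,k}(t)-f_\e(t)^{\otimes k}\|_{L^1}\le\sqrt k\,N^{-2/5},\qquad1\le k\le N .
\]
\end{thm}

\subsection{Fluctuations}

The next two statements are conditional on $\mc G_N$, and $\EE_*$ denotes the conditional expectation. They are centred at $f_\e$, because the deterministic error $f_\e-g=O(\e^2)$ may exceed the effects that they describe.

\begin{thm}[Central limit theorem]\label{thm:CLT}
Assume \eqref{scaling}. Let $t_1,\dots,t_k\in[0,T]$ and $\varphi_1,\dots,\varphi_k\in\mc T$. The variables $\sqrt N\,\la\mu_N(t_j)-f_\e(t_j),\varphi_j\ra$ converge jointly in law to a centred Gaussian vector. Its covariance is that of the functions $\phi^{t_j,\varphi_j}(0)$ under $g_0$.
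\end{thm}

\subsection{The collisional correction}

\begin{thm}[Lenard--Balescu correction]\label{thm:LB}
Assume \eqref{scaling}. There is $T_1\in(0,T]$, depending only on $g$, such that for all $t\le T_1$ and $\varphi\in\mc T$,
\begin{equation}\label{LB}
\lim_{N\to\infty}N\e^3\,\EE_*\la\mu_N(t)-f_\e(t),\varphi\ra=\int_0^t\la Q(g(s)),\phi^{t,\varphi}(s)\ra\di s .
\end{equation}
Moreover,
\begin{equation}\label{Hthm}
\lim_{N\to\infty}\e^3\int F_N(t)\log\frac{F_N(t)}{f_\e(t)^{\otimes N}}=-\int_0^t\la Q(g(s)),\log g(s)\ra\di s .
\end{equation}
\end{thm}

The right hand side of \eqref{LB} is the dual formulation of the linearised KIE system with source $Q(g)$ and zero initial datum. The right hand side of \eqref{Hthm} is the Lenard--Balescu entropy production, which is nonnegative.

\begin{remark}
The exponent $\gamma$ produced by the proof is small. Formula \eqref{LB} suggests that KIE is the correct limit as long as $N\e^3\to\infty$, and we do not reach this threshold. Likewise, Theorem \ref{thm:LB} identifies collisions as a first correction, accumulated over about $1/\e$ plasma periods. It does not derive the Lenard--Balescu equation on its own relaxation time.
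\end{remark}

\section{Estimates on the electric field}\label{sec:field}

\subsection{The particle system}

\begin{lem}\label{lem:wp}
Let $\Gamma<1/2$. For distinct points $X_1,\dots,X_N$, the last equation of \eqref{ODE} has exactly one solution such that $w:=U_N+\e^{-2}G*\rho_N\in W^{2,3}$. The forces in \eqref{ODE} are smooth functions of the positions. The system therefore defines a local flow, and this flow preserves Lebesgue measure.
\end{lem}

\begin{proof}
The equation reads $\e^2\Delta w=m_Xe^w-1$, where $m_X=\exp(-\e^{-2}G*\rho_N)$. This weight behaves like $|x-X_i|^{-\Gamma}$ near $X_i$, so it lies in $L^3$. The function $\e^{-2}G*m_X/\!\int m_X+c$ is a supersolution for large $c$ and a subsolution for very negative $c$. This gives existence, and uniqueness follows from monotonicity.

For $X$ near a configuration $X^0$, choose diffeomorphisms $\Theta_X$ of $\T^2$, smooth in $X$, which equal the translation by $X_i-X_i^0$ near $X_i^0$. Then $m_X\circ\Theta_X$ is $m_{X^0}$ times a smooth positive function of $(x,X)$. The operator $\e^2\Delta-m_Xe^w:W^{2,3}\to L^3$ is invertible. By the implicit function theorem, $X\mapsto w\circ\Theta_X\in W^{2,3}\subset C^1$ is smooth. Hence so is the electron force $-\nabla w(X_i)$. The vector field in \eqref{ODE} is divergence free because the forces do not depend on the velocities.
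\end{proof}

\subsection{The response of the electrons}

Let $\bar U$ and $\bar\rho$ be bounded in $C^\infty(\T^2)$ uniformly in $\e$, with $\int\bar\rho=1$. Assume that $\e^2\Delta\bar U=n-\bar\rho$, where $n=e^{\bar U}$. Set
\[
R=(n-\e^2\Delta)^{-1},\qquad\nu=\rho_N-\bar\rho .
\]
The operator $R$ is self-adjoint. It is bounded uniformly in $\e$ on $L^\infty$ and $L^1$, by the maximum principle, and on each $H^j$, by energy estimates. It maps $L^2$ to $H^2$ with norm at most $C\e^{-2}$. By duality and interpolation,
\begin{equation}\label{Rmap}
\|Ru\|_{H^{\sigma+2}}\le C\e^{-2}\|u\|_{H^\sigma},\qquad-2\le\sigma\le0 .
\end{equation}

\begin{lem}\label{lem:el}
Assume that
\begin{equation}\label{counts}
\|\nu\|_{H^{-5/4}}\le C\delta_N,\qquad\#\{i:|X_i-x|\le r\}\le C(Nr^2+\Lambda)\quad\text{for all }x,r .
\end{equation}
Then $e^{U_N}=n+nu_1+\e^2\Delta u_2$, where $u_1=R\nu$ and
\[
\|u_1\|_{L^8}\ls N^{-1/2},\qquad\|u_2\|_{W^{2,3}}\ls N^{-1},\qquad\|u_2\|_{L^1}\le C\|u_1\|_{L^2}^2+N^{-5/4}.
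\]
\end{lem}

\begin{proof}
The bound on $u_1$ follows from \eqref{Rmap} and the embedding $H^{3/4}\subset L^8$. The function $y=u_1+\e^{-2}G*\nu$ solves $\e^2\Delta y=nu_1$, so $\|y\|_{W^{2,3}}\ls N^{-1/2}$.

Cut $G$ smoothly at the distance $r=N^{-1/2}$. The outer part has $H^{5/4}$ norm at most $Cr^{-1/4}|\log r|$. The inner part sees at most $C\Lambda$ ions. If $d(x)$ is the distance from $x$ to the nearest ion, it follows that
\[
|u_1(x)|\le N^{-1/4}\big(1+|\log d(x)|\big).
\]
Since $\int d^{-1}\di x\le CN$, Jensen's inequality gives $\|e^{|u_1|}\|_{L^{12}}\le C$.

Let $\Psi(y)=e^y-1-y$. The function $\bar U+u_1+u_2$ solves the Poisson--Boltzmann equation if
\[
u_2=-R\big(n\Psi(u_1+u_2)\big).
\]
On the ball $\|u_2\|_\infty\le N^{-1/2}$, H\"older's inequality gives $\|\Psi(u_1+u_2)\|_{L^3}\ls N^{-1}$ and $\|\Psi'(u_1+u_2)\|_{L^2}\ls N^{-1/2}$. By \eqref{Rmap}, the right hand side is a contraction of this ball. Its fixed point has $\|u_2\|_\infty\ls N^{-1}$ and $\e^2\Delta u_2=nu_2+n\Psi(u_1+u_2)$, which gives the $W^{2,3}$ bound. By Lemma \ref{lem:wp}, $U_N=\bar U+u_1+u_2$. The $L^1$ bound follows from $\Psi(y)\le y^2+|y|^3e^{|y|}$.
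\end{proof}

\section{Linear stability}\label{sec:lin}

A \emph{background} is a family $(q,W)=(q_\e,W_\e)$ which converges to $(g,U)$ in $C([0,T];\mc S\times C^\infty)$ as $\e\to0$. With $n=e^W$, we study the system
\begin{equation}\label{lin}
\partial_th+v\cdot\nabla_xh-\nabla W\cdot\nabla_vh-\nabla u\cdot\nabla_vq=S,\qquad(n-\e^2\Delta)u=\rho_h+r .
\end{equation}
We will often use the following consequence of the method of characteristics. If $\partial_th+v\cdot\nabla_xh+F\cdot\nabla_vh=S$, then
\begin{equation}\label{transport}
\|h(t)\|_s\le C\|h(t_0)\|_s+C\Big|\int_{t_0}^t\|S\|_s\Big|,
\end{equation}
where $C$ depends on $s$, $T$ and $\sup_t\|F\|_{C^s}$.

\subsection{Reduction to the potential}

Let $I=[t_0,t_1]\subset[0,T]$ have length at most $T_1$. For a kernel $a(t,s,x,w)\in\R^2$, bounded in $\mc S$ for $t_0\le s\le t\le t_1$, define
\[
T_au(t,x)=\int_{t_0}^t\!\int\nabla u(s,x-(t-s)w)\cdot a(t,s,x,w)\di w\di s,\qquad
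|a|_j=\sup_{t,s}\sum_{|\alpha|\le j,\,|\beta|\le2}\|\partial_x^\alpha\partial_w^\beta a\|_{L^1_{x,w}} .
\]
In this section $\|\cdot\|$ is the norm of $L^2(I\times\T^2)$.

\begin{lem}[after \cite{HKR}]\label{lem:T}
We have $\|T_au\|\le C|a|_0^{1/3}|a|_3^{2/3}\|u\|$.
\end{lem}

\begin{proof}
Write $a=\sum_la_l(t,s,w)e^{il\cdot x}$. Then $|\hat a_l(t,s,\xi)|\le c_l\la\xi\ra^{-2}$, with $c_l=C\min(|a|_0,|l|^{-3}|a|_3)$. On the Fourier mode $k$, the operator $T_{a_l}$ acts in time with a kernel bounded by $c_l|k|\la(t-s)k\ra^{-2}$. By Schur's test its norm is at most $\pi c_l$. It remains to sum over $l$.
\end{proof}

Let $(X,V)(s)$ be the characteristic of the force $-\nabla W$ which passes through $(x,v)$ at time $t$. Then $X(s)=x-(t-s)w$, where
\[
w=v+\frac1{t-s}\int_s^t(\sigma-s)\nabla W(\sigma,X(\sigma))\di\sigma .
\]
Each derivative of $w-v$ in $(x,v)$ is $O(T_1)$. For small $T_1$, the map $v\mapsto w$ is therefore a diffeomorphism. We integrate the first equation of \eqref{lin} along characteristics from $t_0$, integrate in $v$, and change variables. This gives
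\begin{equation}\label{P}
Pu:=(n-\e^2\Delta-T_a)u=\rho_{h^0}+r,\qquad a=\nabla_vq(s,X(s),V(s))\,\Big|\det\frac{\partial v}{\partial w}\Big| .
\end{equation}
Here $h^0$ solves the first equation of \eqref{lin} with $u=0$ and $h^0(t_0)=h(t_0)$. The kernel $a$ is bounded in $\mc S$. If $a^*(x,w)=\nabla_vg(t_0,x,w)$, then $|a-a^*|_3\to0$ as $(T_1,\e)\to0$, uniformly in $t_0$.

\subsection{Uniform estimates}

\begin{lem}\label{lem:P}
There is $T_1>0$, depending only on $g$, such that for small $\e$ the operator $P:L^2(I;H^2)\to L^2(I;L^2)$ is invertible. Uniformly in $\e$ and $I$,
\[
\|P^{-1}u\|_{L^2H_\e^{\sigma+2}}\le C\|u\|_{L^2H_\e^\sigma}\quad(0\le\sigma\le1),\qquad\|P^{-1}u\|_{L^2H^j}\le C_j\|u\|_{L^2H^j}\quad(j\in\mathbb N).
\]
\end{lem}

\begin{proof}
For fixed $\e$, $T_a(n-\e^2\Delta)^{-1}$ is a Volterra operator with a bounded kernel on each $H^j$. So $P$ is invertible and its inverse preserves regularity. We have to prove the uniform bounds. Write $\|u\|_\e$ for the norm of $L^2H^2_\e$, and let $P^*=\rho_g(t_0,x)-\e^2\Delta-T_{a^*}$.

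Take a smooth partition of unity $(\chi_j)$ subordinate to balls $B(x_j,\varrho)$. Let $P_j$ be $P^*$ with its coefficients frozen at $x_j$. Its Fourier--Laplace symbol is
\[
\e^2|k|^2+\rho_g(t_0,x_j)+\mc L(t_0,x_j,\lambda/|k|,k/|k|),
\]
the last term being absent for $k=0$. By \eqref{Penrose}, the Paley--Wiener theorem and causality, $\|u\|_\e\le C_0\|P_ju\|$, with $C_0$ independent of $\varrho$.

Next we bound commutators. Clearly $\|[\e^2\Delta,\chi_j]u\|\le C_\varrho\,\e\|u\|_\e$. For any kernel $a'$, and with $y=x-(t-s)w$,
\[
[\chi_j,T_{a'}]u=T_{(\chi_j(x)-\chi_j(y))a'}u-\int_{t_0}^t\!\int u(s,y)\nabla\chi_j(y)\cdot a'\di w\di s .
\]
By Lemma \ref{lem:T} and Minkowski's inequality, this has norm at most $C_{\varrho,a'}T_1\|u\|$.

Let $\tilde\chi_j$ be a cutoff at scale $\varrho$ which equals $1$ on $B(x_j,\varrho)$. The kernel $a'=\tilde\chi_j(x)(a^*(x,w)-a^*(x_j,w))$ has $|a'|_0\le C\varrho^3$ and $|a'|_3\le C$. So $T_{a'}$ has norm at most $C\varrho$. Together with the commutator bounds, this gives
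\[
\|\chi_ju\|_\e\le C_0\|P_j\chi_ju\|\le C_0\|P^*u\|+C\varrho\|\chi_ju\|+C_\varrho(\e+T_1)\|u\|_\e .
\]
Fix $\varrho$ so that $C\varrho\le1/2$, absorb the second term, and sum over $j$. The norm of $P-P^*$ on $L^2$ tends to zero with $(T_1,\e)$. Hence $\|u\|_\e\le C\|Pu\|$ when $T_1$ and $\e$ are small.

Finally, $[\partial_x,P]=\partial_xn-T_{\partial_xa}$, and this operator and its iterated commutators with $\partial_x$ are bounded on $L^2$. This gives the $H^j$ bounds by induction, and also the case $\sigma=1$. The other values of $\sigma$ follow by interpolation.
\end{proof}

The same commutation shows that $T_{a'}$ is uniformly bounded on $L^2H^\sigma_\e$, $0\le\sigma\le1$, for every kernel $a'$ bounded in $\mc S$. The time $T_1$ of Lemma \ref{lem:P} is the one in Theorem \ref{thm:LB}.

\begin{prop}\label{prop:lin}
Fix a background and let $\e$ be small. On any closed subinterval of $[0,T]$, let $S$ and $r$ be continuous with values in $\mc S$ and $C^\infty$, and prescribe $h=h_*\in\mc S$ at either endpoint. Then \eqref{lin} has a unique solution. For every $s$ there are $s'$ and $C_s$, independent of $\e$, such that
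\[
\sup_t\big(\|h\|_s+\|u\|_{C^s}\big)\le C_s\Big(\|h_*\|_{s'}+\sup_t\|S\|_{s'}+\sup_t\|r\|_{C^{s'}}\Big).
\]
The index $s'$ depends only on $s$ and $g$.
\end{prop}

\begin{proof}
On an interval of length $T_1$, solve \eqref{P}. Lemma \ref{lem:P} bounds $u$ in every $L^2H^j$. Then \eqref{transport} bounds $h$, and the second equation of \eqref{lin} bounds $u$ at each time. Only finitely many derivatives are lost, and finitely many such steps cover $[0,T]$. The Penrose condition is invariant under $(t,v)\mapsto(-t,-v)$, so the same argument applies backwards in time.
\end{proof}

\section{Quasineutral limit and the dual equation}\label{sec:QN}

By \cite{GPI21}, system \eqref{VPME} has a unique global solution with bounded density for every rapidly decaying bounded datum. The usual bootstrap between Schauder estimates and characteristics shows that $f_\e\in C([0,T];\mc S)$ for each $\e$.

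\begin{prop}\label{prop:QN}
For every $s$ we have $\sup_{t\le T}(\|f_\e-g\|_s+\|U_\e-U\|_{C^s})=O(\e^2)$ as $\e\to0$.
\end{prop}

\begin{proof}
The pair $(g+h,U+u)$ solves \eqref{VPME} if and only if $(h,u)$ solves \eqref{lin} on the background $(g,U)$, with
\[
S=\nabla u\cdot\nabla_vh,\qquad r=\e^2\Delta U-\rho_g\Psi(u).
\]
Start from $(h_0,u_0)=0$, and let $(h_{j+1},u_{j+1})$ solve this system with zero initial datum and with sources computed from $(h_j,u_j)$. By Proposition \ref{prop:lin} and induction, $(h_j,u_j)=O(\e^2)$ and $(h_{j+1}-h_j,u_{j+1}-u_j)=O(\e^{2j+2})$ in every norm. Thus $(q,W)=(g+h_J,U+u_J)$ is a background, and it solves \eqref{VPME} up to errors $O(\e^{2J})$.

Now let $(h,u)=(f_\e-q,U_\e-W)$. This pair solves \eqref{lin} on the background $(q,W)$, with $h(0)=0$ and
\[
S=\nabla u\cdot\nabla_vh+O(\e^{2J}),\qquad r=-e^W\Psi(u)+O(\e^{2J}).
\]
Fix $s$ larger than the index $s'$ which Proposition \ref{prop:lin} associates with the index $0$. Put $Y=\|h\|_s+\e^{2J}$, and consider an interval $[0,t]$ on which $Y\le\e^J$.

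The equation for $u$ is $\e^2\Delta u=e^W(e^u-1)-\rho_h+O(\e^{2J})$. The maximum principle gives $\|u\|_\infty\le CY$. Schauder estimates then give $\|u\|_{C^{s+1,1/2}}\le C\e^{-p}Y$, with $p$ depending only on $s$. We take $J>p$. Proposition \ref{prop:lin} now yields $\|u\|_\infty\le C\e^{2J-2p}$. By interpolation there is $p'\ge0$, again depending only on $s$, such that
\[
\|u\|_{C^{s+1}}\le\e^p\|u\|_{C^{s+1,1/2}}+C\e^{-p'}\|u\|_\infty\le CY+C\e^{2J-2p-p'} .
\]
Apply \eqref{transport} with the force $-\nabla(W+u)$ and the source $\nabla u\cdot\nabla_vq+O(\e^{2J})$. Gr\"onwall's inequality gives $Y\le C\e^{2J-2p-p'}$. If $J\ge2p+p'+2$, this improves the assumed bound, which therefore holds on $[0,T]$.
\end{proof}

From now on we abbreviate
\[
f=f_\e,\quad E=-\nabla U_\e,\quad n=e^{U_\e},\quad R=(n-\e^2\Delta)^{-1},\quad D=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v .
\]
The pair $(f,U_\e)$ is a background, and $\partial_tE=-\nabla R\,\partial_t\rho_f$ is uniformly bounded. Since $f$ is transported, $f\le Ce^{-c|v|}$ and $\log f\to\log g$ in $C([0,T];\mc T)$.

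We call a deterministic vector field $b(s,x,v)$, defined on $[0,T]$ or on a shorter initial interval, \emph{admissible} if it is bounded by $\la v\ra^4$ together with its derivatives in $(s,x,v)$ up to order two. A fixed multiple of $\nabla_v\log f$ is admissible.

\begin{lem}\label{lem:dual}
For $t\le T$ and $\varphi\in\mc T$, the equation
\begin{equation}\label{dual}
D\phi+R\dv_x\int f\nabla_v\phi\di v=0,\qquad\phi(t)=\varphi,
\end{equation}
has a solution $\phi_\e^{t,\varphi}$ on $[0,t]$. There are $m_0\ge2$ and $C$, depending only on $g$, such that if $\|\varphi\|_{(m_0)}\le1/C$, then $\|\phi_\e^{t,\varphi}(s)\|_{(3)}\le1$ and $\nabla_v\phi_\e^{t,\varphi}$ is admissible. As $\e\to0$, $\phi_\e^{t,\varphi}$ converges in $C([0,t];\mc T)$ to the unique solution of \eqref{dual0}.
\end{lem}

\begin{proof}
Let $\{f,\phi\}=\nabla_xf\cdot\nabla_v\phi-\nabla_vf\cdot\nabla_x\phi$, so that $\int\{f,\phi\}\di v=\dv_x\int f\nabla_v\phi\di v$. Solve \eqref{lin} backwards on the background $(f,U_\e)$, with $S=r=0$ and $h(t)=\{f(t),\varphi\}\in\mc S$. Define $\phi$ by $D\phi=-u$ and $\phi(t)=\varphi$.

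The operator $D$ is a derivation of the bracket and $Df=0$. Hence $D\{f,\phi\}=\nabla u\cdot\nabla_vf=Dh$, so $h=\{f,\phi\}$ and \eqref{dual} holds. The bounds follow from Proposition \ref{prop:lin}; time derivatives are read from the equation.

The pair $(h,u)$ constructed for $\e'<\e$ solves the system for $\e$ up to errors $O(\e^2)$. By Proposition \ref{prop:lin} the family is Cauchy, and the limit of $\phi$ solves \eqref{dual0}. The same comparison applies to $h=\{g,\phi\}$ and $u=\rho_h/\rho_g$ for any solution $\phi$ of \eqref{dual0}. This gives uniqueness.
\end{proof}

We now fix the parameters. With $\kappa_0>0$ a sufficiently small numerical constant, let
\begin{equation}\label{params}
m=m_0+2,\qquad\kappa=\frac{\kappa_0}m,\qquad\gamma=\frac{\kappa}{40(m+1)} .
\end{equation}

\section{Comparison with independent particles}\label{sec:comp}

\subsection{The equation for the fluctuations}

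Let $\zeta=\mu_N-f$ and $\nu=\int\zeta\di v$. For a vector field $b$, put $J_b=\int b\,\zeta\di v$. We set $K(0)=0$. Whenever \eqref{counts} holds, Lemma \ref{lem:el} shows that $\dot V_i=(E+\mc E)(X_i)$, where
\[
\mc E=\e^{-2}K*(\nu-nu_1)-\nabla u_2,\qquad u_1=R\nu .
\]
Consequently
\begin{equation}\label{zeta}
\frac{\mathrm d}{\mathrm dt}\la\zeta,\phi\ra=\la\zeta,D\phi\ra+\la\mu_N,\mc E\cdot\nabla_v\phi\ra .
\end{equation}
Away from the ions, $\e^{-2}K*(\nu-nu_1)=-\nabla R\nu$. Hence, if $\phi$ solves the equation in \eqref{dual},
\begin{equation}\label{duhamel}
\la\zeta(t),\phi(t)\ra-\la\zeta(0),\phi(0)\ra=\int_0^t\mc N[\nabla_v\phi]\di s,
\end{equation}
where
\[
\mc N[b]=\e^{-2}\la\zeta,b\cdot K*\nu\ra-\e^{-2}\la J_b,K*(nR\nu)\ra-\la\mu_N,b\cdot\nabla u_2\ra .
\]
The function $\log f$ is such a solution, since $D\log f=0$ and $\int\nabla_vf\di v=0$. As $\int f\log f$ is constant,
\begin{equation}\label{A}
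A(t):=\sum_i\log\frac{g_0(Z_i(0))}{f(t,Z_i(t))}=-N\int_0^t\mc N[\nabla_v\log f]\di s .
\end{equation}

\subsection{The stopping time}

Let $\theta$ be the first time at which one of the following inequalities fails, with $\theta=T$ if there is no such time in $[0,T]$:
\begin{gather}
A(t)<\Lambda,\label{S1}\\
\|\nu(t)\|_{H^{-m}}<\Lambda^{1/4}N^{-1/2},\label{S2}\\
\max_i|V_i(t)|<2\Lambda^2,\qquad\min_{i\ne j}|X_i(t)-X_j(t)|>e^{-3\Lambda}.\label{S3}
\end{gather}
By \eqref{S3} and Lemma \ref{lem:wp}, the solution exists on $[0,\theta]$. The flow preserves volume, so \eqref{S1} gives, for every $t$ and every Borel set $\mc Z$,
\begin{equation}\label{dom}
\PP\big(\theta\ge t,\ Z(t)\in\mc Z\big)\le e^\Lambda f(t)^{\otimes N}(\mc Z).
\end{equation}

We use three concentration estimates for independent, identically distributed variables $z_1,\dots,z_N$. Let $y\ge1$.
\begin{itemize}
\item \emph{Bernstein's inequality}, in a Hilbert space \cite{Pi}. If $\psi$ is centred, then with probability at least $1-2e^{-y}$,
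\[
\Big|\frac1N\sum_i\psi(z_i)\Big|\le C\Big(\|\psi\|_{L^2}\sqrt{y/N}+\|\psi\|_\infty\,y/N\Big).
\]
\item \emph{The Gin\'e--Lata{\l}a--Zinn inequality} \cite{GLZ}. Let $h(z,z')$ be bounded, symmetric and centred in each variable. Let $\|h\|_2$ be its $L^2$ norm, $\|h\|_{\rm op}$ its operator norm on $L^2$, and $\|h\|_*=\sup_z\|h(z,\cdot)\|_{L^2}$. With probability at least $1-Ce^{-y}$,
\[
\Big|\sum_{i\ne j}h(z_i,z_j)\Big|\le C\Big(N\|h\|_2\,y^{1/2}+N\|h\|_{\rm op}\,y+N^{1/2}\|h\|_*\,y^{3/2}+\|h\|_\infty\,y^2\Big).
\]
\item \emph{Disjoint occurrence.} Consider pairs or triples of indices having some property which depends only on their own variables. If their expected number is $a$, then by independence the probability of finding $j$ disjoint ones is at most $a^j/j!$.
\end{itemize}

By Bernstein's inequality at time zero, $\PP(\theta=0)\le C\exp(-c\Lambda^{1/4})$. We work on $\{\theta>0\}$ from now on. An event is \emph{negligible} if its probability is at most $N^Ce^{-2\Lambda}$. A property of configurations is \emph{typical} at time $t$ if it fails with $f(t)^{\otimes N}$-probability at most $N^Ce^{-8\Lambda}$.

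A \emph{pair function} is a deterministic function $h(t,z,z')$ which is bounded by $N^C\la v\ra^C\la v'\ra^C$ together with its first derivatives. Its norms are taken on $\{|v|,|v'|\le\Lambda^2\}$ with respect to the measure $f(t)$, and then maximised over $t$.

\begin{lem}\label{lem:typ}
Fix an admissible field $b$ and a pair function $h$. Outside a negligible event, the following hold for all $t\le\theta$.
\begin{enumerate}[(a)]
\item Condition \eqref{counts} holds, $\|J_b\|_{H^{-5/4}}\le C\delta_N$, and $W_1(\mu_N,f)\le CN^{-1/4}$.
\item For $N^{-2}\le r\le N^{-1/2}$, the number of pairs of ions within distance $r$ is $\ls N^2r^2+1$.
\item $\max_i\big|\int h(Z_i,z')\,\zeta(\mathrm dz')\big|\ls N^{-1/2}\|h\|_*+N^{-1}\|h\|_\infty+N^{-10}$.
\item If $h$ is symmetric and $h(z,z)=0$, then
\[
N|\la\zeta\otimes\zeta,h\ra|\le C\big(\Lambda^{1/2}\|h\|_2+\Lambda\|h\|_{\rm op}+\Lambda^{3/2}N^{-1/2}\|h\|_*+\Lambda^2N^{-1}\|h\|_\infty\big)+N^{-10}.
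\]
\end{enumerate}
\end{lem}

\begin{proof}
We first show that these bounds are typical at each fixed time. We may replace $f$ by its normalised restriction to $|v|\le\Lambda^2$. This changes all probabilities, and all the quantities involved, by at most $N^Ce^{-c\Lambda^2}$.

Since $\|\delta_x\|_{H^{-5/4}}\le C$, Bernstein's inequality gives the Sobolev bounds. It gives the counts in \eqref{counts} when applied to all dyadic squares of side at least $N^{-1/2}$, and it gives (c) after conditioning on $z_i$. The mean of $W_1(\mu_N,f)$ is at most $CN^{-1/4}$ by \cite[Theorem 1]{FG}. By the bounded differences inequality, its deviation is typically $\ls N^{-1/2}$.

For (b) it suffices to consider dyadic $r$. Typically there are at most $C(N^2r^2+\Lambda)$ disjoint pairs within distance $r$, and each ion has at most $C\Lambda$ neighbours within that distance. Every close pair meets a maximal disjoint family, which gives the bound.

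For (d), let $h_1(z)=\int h(z,z')f(\mathrm dz')$ and $\tilde h=h-h_1(z)-h_1(z')+\la f,h_1\ra$. Then
\[
N\la\zeta\otimes\zeta,h\ra=\frac1N\sum_{i\ne j}\tilde h(z_i,z_j)-\la f,h_1\ra-2\la\zeta,h_1\ra .
\]
Each norm of $\tilde h$ is at most four times that of $h$, so the Gin\'e--Lata{\l}a--Zinn inequality bounds the sum. The other two terms are typically at most $C\|h\|_2$ and $C\delta_N\|h\|_*$.

By \eqref{dom}, outside a negligible event all these bounds hold at every time $t\in e^{-5\Lambda}\mathbb N$ with $t\le\theta$. Between two such times the positions move by at most $2\Lambda^2e^{-5\Lambda}$. Moreover $\|\delta_x-\delta_y\|_{H^{-5/4}}\le C|x-y|^{1/4}$. So \eqref{counts} and (b) hold on all of $[0,\theta]$. By Lemma \ref{lem:el} and \eqref{S3}, the forces are then at most $e^{4\Lambda}$, and the velocities move by at most $e^{-\Lambda}$ between two grid times. The remaining quantities are H\"older continuous in $(t,Z)$ with constant $N^C$, so their bounds also extend to all times.
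\end{proof}

In particular, \eqref{zeta}--\eqref{A} are valid on $[0,\theta]$ outside a negligible event. All constants are uniform over admissible fields, so we may use polynomially many of them at once.

\section{Close encounters}\label{sec:close}

\subsection{A virial inequality}

The following deterministic estimate covers encounters of any number of particles, at any relative speeds. We write $x_{ij}=x_i-x_j$ and $v_{ij}=\dot x_{ij}$.

\begin{lem}\label{lem:virial}
Let $x_1,\dots,x_k\in\R^2$ solve $\ddot x_i=\Gamma\sum_{l\ne i}x_{il}/|x_{il}|^2+F_i$ on an interval $I$. Assume that $e^{-L}\le|x_{ij}|\le1$ for $i\ne j$, where $L\ge2$, and that $\int_I|F_i|\le\sqrt\Gamma$. Then
\[
\int_I\mc Q\di t\le Ck^3L^2,\qquad\text{where }\ \mc Q=\sum_{i\ne j}\frac{|v_{ij}|+\sqrt\Gamma}{|x_{ij}|}.
\]
\end{lem}

\begin{proof}
Let $\lambda=MkL\sqrt\Gamma$, with $M\ge1$ to be chosen. Set
\[
[v]=(\lambda^2+|v|^2)^{1/2},\qquad\eta(v)=v/[v],\qquad\omega(x)=|x|^{1/L-1}x,\quad\omega(0)=0 .
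\]
The map $\omega$ is the gradient of a convex function. On the unit ball, $|\omega|\le1$ and $|\omega(x)-\omega(y)|\le4|x-y|/|x|$. For $e^{-L}\le|x|\le1$ we have $\nabla\omega(x)\ge(eL|x|)^{-1}\mathrm{Id}$.

Let $\omega_{ij}=\omega(x_{ij})$ and $\mc M=\sum_{i,j}\eta(v_{ij})\cdot\omega_{ij}$, so that $|\mc M|\le k^2$. The vectors $p_{ij}=\nabla\eta(v_{ij})\omega_{ij}$ satisfy $p_{ji}=-p_{ij}$ and $|p_{ij}|\le1/\lambda$. Therefore
\[
\dot{\mc M}=\sum_{i\ne j}\frac{v_{ij}\cdot\nabla\omega(x_{ij})v_{ij}}{[v_{ij}]}+\Gamma\sum_j\sum_{i\ne l}\frac{x_{il}}{|x_{il}|^2}\cdot(p_{ij}-p_{lj})+2\sum_{i,j}F_i\cdot p_{ij}.
\]
In the middle term we decompose
\[
p_{ij}-p_{lj}=\frac{\omega_{ij}-\omega_{lj}}{[v_{ij}]}-\frac{v_{ij}\otimes v_{ij}}{[v_{ij}]^3}(\omega_{ij}-\omega_{lj})+\big(\nabla\eta(v_{ij})-\nabla\eta(v_{lj})\big)\omega_{lj}
\]
and take the product of each piece with $x_{il}/|x_{il}|^2$.

The first product is nonnegative, because $\omega$ is monotone and $x_{ij}-x_{lj}=x_{il}$. For $j=i$ it is at least $(e\lambda|x_{il}|)^{-1}$. The second vanishes for $j=i$, and otherwise its modulus is at most $4|v_{ij}|/(\lambda^2|x_{ij}|)$. The third has modulus at most $C|v_{il}|/(\lambda^2|x_{il}|)$. Hence
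\[
\dot{\mc M}\ge\frac1{eL}\sum_{i\ne j}\frac1{|x_{ij}|}\Big(\frac{|v_{ij}|^2}{[v_{ij}]}+\frac\Gamma\lambda\Big)-\frac{Ck\Gamma}{\lambda^2}\mc Q-\frac{2k}\lambda\sum_i|F_i| .
\]
Since $\lambda\ge\sqrt\Gamma$, we have $|v|^2/[v]+\Gamma/\lambda\ge c(\sqrt\Gamma/\lambda)(|v|+\sqrt\Gamma)$; to see this, separate the cases $|v|\le\lambda$ and $|v|>\lambda$. The first two terms on the right are therefore at least $(c/M-C/M^2)\mc Q/(kL^2)$. We fix $M$ large and integrate over $I$.
\end{proof}

\subsection{The closest encounters}

Let $r_0$ be the largest dyadic number not exceeding $N^{-21/20}$.

\begin{lem}\label{lem:closest}
Outside a negligible event, $\max_i|V_i|\le\Lambda^2+1$ on $[0,\theta]$, and
\begin{equation}\label{closest}
\int_0^\theta\sum_{i\ne j}\mathbf 1_{|X_{ij}|\le r_0}\frac{|V_{ij}|+\sqrt\Gamma}{|X_{ij}|}\di t\ls N^{19/20}.
\end{equation}
\end{lem}

\begin{proof}
Cut $[0,\theta]$ into windows of length at most $\tau=N^{-19/20}$, starting at the multiples of $\tau$. At the start of a window, link two ions if their distance is at most $10\Lambda^2\tau$. A \emph{witness} is either a connected triple, or a linked pair with $\min_{0\le s\le\tau}|X_{ij}+sV_{ij}|\le2r_0$. An ion is \emph{exceptional} if it belongs to a witness. The exceptional ions form a union of connected components. Every other component has one or two elements.

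Under $f^{\otimes N}$, the expected number of witnesses is at most $CN^3(\Lambda^2\tau)^4+CN^2r_0\tau\le C$. Typically, a maximal disjoint family of witnesses therefore has at most $\Lambda$ members. Every exceptional ion is within distance $20\Lambda^2\tau$ of an ion of this family. By \eqref{counts} and \eqref{dom}, outside a negligible event every window starts with at most $C\Lambda^2$ exceptional ions, and with all speeds at most $\Lambda^2$.

During the window, ions in different components stay at distance at least $\tau$, by \eqref{S3}. Each component has diameter $\ls\tau$, so we lift it to $\R^2$. It then solves the system of Lemma \ref{lem:virial}, where $F_i$ collects the other components, the electrons and the smooth part of $K$. By \eqref{counts} and Lemma \ref{lem:el},
\[
|F_i|\le C\e^{-2}\Big(1+\frac\Lambda{N\tau}\Big)\ls1 .
\]

Consider a pair which is not exceptional. As long as its separation exceeds $r_0$, its deviation from free flight is $\ls\tau^2\Gamma/r_0\ls N^{-37/20}$. This is much smaller than $r_0$, so the pair never comes within distance $r_0$. Thus only exceptional components contribute to \eqref{closest}. By Lemma \ref{lem:virial} with $L=3\Lambda$, they contribute $\ls1$ per window, which proves \eqref{closest}.

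The same estimates show that each velocity changes by $\ls N^{-1/2}$ during a window. This gives the bound on the speeds.
\end{proof}

\subsection{The short range part of the force}

Let $\chi$ be a smooth radial cutoff, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. For dyadic $r\le1/4$, put $K_r=K\chi(\cdot/r)$ and $M_r=K_r-K_{r/2}$. The kernel $M_r$ is odd and supported in $\{r/4\le|x|\le r\}$, and $|\nabla^jM_r|\le Cr^{-1-j}$.

\begin{lem}\label{lem:force}
Outside a negligible event, $\int_0^\theta\la\mu_N,|\mc E|\ra\di t\ls N^{-1/2}$.
\end{lem}

\begin{proof}
The terms containing $u_1$ and $u_2$ are bounded by Lemma \ref{lem:el}. Let $r_1$ be the largest dyadic number not exceeding $N^{-1/2}$. By Lemma \ref{lem:typ}(c), $|(K-K_{r_1})*\nu(X_i)|\ls N^{-1/2}$. For $r_0<r\le r_1$, Lemma \ref{lem:typ}(b) gives
\[
\la\mu_N,|M_r*\nu|\ra\ls r+\frac1{N^2r}\ls N^{-1/2}.
\]
Finally, \eqref{closest} gives $\int_0^\theta\la\mu_N,|K_{r_0}*\nu|\ra\ls r_0+N^{-2}\Gamma^{-1/2}N^{19/20}\ls N^{-1/2}$.
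\end{proof}

\begin{prop}\label{prop:short}
Let $b$ be admissible and let $\ell\in[r_0,1/4]$ be dyadic. Outside a negligible event, for all $t\le\theta$,
\[
N\Big|\int_0^t\la\zeta,b\cdot K_\ell*\nu\ra\di s\Big|\ls\ell^{1/21}.
\]
\end{prop}

\begin{proof}
Write $b'=b(z')$. For an odd kernel $M$,
\[
\la\zeta,b\cdot M*\nu\ra=\tfrac12\la\zeta\otimes\zeta,(b-b')\cdot M(x-x')\ra .
\]
Take first $M=K_{r_0}$. The terms containing $f$ are $\ls\|K_{r_0}\|_{L^1}\le Cr_0$. In the remaining term we use $|b(Z_i)-b(Z_j)|\ls|V_{ij}|+|X_{ij}|$, together with $r_0\le\sqrt\Gamma$ and \eqref{closest}. After multiplication by $N$, the total contribution is $\ls N^{-1/20}\le Cr_0^{1/21}$.

Now take $M=M_r$ with $r_0<r\le\ell$. Let $\tau_r=r^{9/10}$ and define
\[
\Xi(x,u)=\int_0^{\tau_r}\Big(1-\frac s{\tau_r}\Big)M(x+su)\di s,\qquad\bar M(x,u)=\frac1{\tau_r}\int_0^{\tau_r}M(x+su)\di s .
\]
Then $u\cdot\nabla_x\Xi=\bar M-M$. We evaluate these functions at $(x-x',v-v')$ and set $\psi=\frac12(b-b')\cdot\Xi$. By \eqref{zeta} in each variable,
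\begin{equation}\label{corrector}
\la\zeta,b\cdot M*\nu\ra=-\frac{\mathrm d}{\mathrm dt}\la\zeta\otimes\zeta,\psi\ra+\la\zeta\otimes\zeta,h\ra+2\la\mu_N,\mc E\cdot\beta\ra,
\end{equation}
where $\beta(z)=\int\nabla_v\psi(z,z')\,\zeta(\mathrm dz')$ and
\[
2h=(b-b')\cdot\bar M+\big(Db-(Db)'\big)\cdot\Xi+(b-b')\cdot\big((E(x)-E(x'))\cdot\nabla_u\big)\Xi .
\]
The pair functions $\psi$ and $h$ are symmetric and vanish on the diagonal.

For fixed $u$, Minkowski's inequality gives
\[
\|\Xi\|_{L^2_x}+\|\nabla_u\Xi\|_{L^2_x}\le Cr^{4/5},\qquad|\Xi|+|\nabla_u\Xi|\le Cr^{-1/5},\qquad\|\bar M\|_{L^1_x}\le Cr .
\]
For $|u|\le2\Lambda^2$, the path $x+su$ spends a time $\ls r/|u|$ in the support of $M$. Hence $|\bar M|\ls\min(1/r,1/(\tau_r|u|))$, and $\|\bar M\|_{L^2_x}^2\ls r^{1/10}/|u|$. The singularity $1/|u|$ is locally integrable in $\R^2$. On the support of $\bar M$ we also have $|b-b'|\ls r+|v-v'|$. Altogether,
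\begin{gather*}
\|h\|_*+\|\psi\|_*\ls r^{1/20},\qquad\|h\|_\infty+\|\psi\|_\infty\ls r^{-9/10},\\
\|\nabla_v\psi\|_*\ls r^{4/5},\qquad\|\nabla_v\psi\|_\infty\ls r^{-1/5}.
\end{gather*}

Multiply \eqref{corrector} by $N$ and integrate in time. The norms $\|\cdot\|_2$ and $\|\cdot\|_{\rm op}$ are at most $\|\cdot\|_*$. So by Lemma \ref{lem:typ}(d) the first two terms contribute $\ls r^{1/20}+N^{-1}r^{-9/10}$. By Lemma \ref{lem:typ}(c) and Lemma \ref{lem:force}, the third contributes $\ls r^{4/5}+N^{-1/2}r^{-1/5}$. Since $r\ge N^{-21/20}$, each of these is $\ls r^{1/20}$. It remains to sum over dyadic $r$.
\end{proof}

\section{Combined limit: proof of Theorems \ref{thm:KIE} and \ref{thm:CLT}}\label{sec:proof}

\subsection{Reduction of the nonlinear term}

Choose a dyadic $\ell_1\le\Lambda^{-2}$, with $\ell_1^{-1}\ls1$, so small that the bound in Proposition \ref{prop:short} for $\ell=\ell_1$ is at most $\Lambda^{-1}$. Define the quadratic form
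\[
\mc B_b(\zeta)=\e^{-2}\big\la J_b,\ (K-K_{\ell_1})*\nu-K*(nR\nu)\big\ra .
\]
By \eqref{Rmap}, the underlying bilinear form in $(J_b,\nu)$ satisfies
\begin{equation}\label{Bbound}
|\mc B_b(\zeta)|\ls\|J_b\|_{H^{-3/2}}\|\nu\|_{H^{-3/2}} .
\end{equation}

\begin{lem}\label{lem:N}
Let $b$ be admissible. Outside a negligible event, for all $t\le\theta$,
\begin{equation}\label{Nred}
N\int_0^t\mc N[b]\di s=N\int_0^t\Big(\mc B_b(\zeta)+\Big\la u_2,\dv_x\int fb\di v\Big\ra\Big)\di s+O(1).
\end{equation}
In particular, $|\int_0^t\mc N[b]\di s|\ls N^{-1}$.
\end{lem}

\begin{proof}
Two terms have been discarded. The first contains $K_{\ell_1}$, and is at most $\e^{-2}\Lambda^{-1}\le1$. The second is $N\int\la J_b,\nabla u_2\ra$. To bound it, mollify $\nabla u_2\in W^{1,3}\subset C^{0,1/3}\cap H^1$ at the scale $1/N$. The total variation of $J_b$ is $\ls1$, so
\[
|\la J_b,\nabla u_2\ra|\ls\big(N^{-1/3}+N^{1/4}\|J_b\|_{H^{-5/4}}\big)\|u_2\|_{W^{2,3}}\ls N^{-5/4}.
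\]
The last assertion follows from \eqref{Bbound} and Lemmas \ref{lem:el} and \ref{lem:typ}.
\end{proof}

Combining this with \eqref{duhamel} and Lemma \ref{lem:dual} gives the following estimate. For fixed $t$ and $\varphi\in\mc T$, on $\{\theta\ge t\}$ and outside a negligible event,
\begin{equation}\label{linearise}
\big|\la\zeta(t),\varphi\ra-\la\zeta(0),\phi_\e^{t,\varphi}(0)\ra\big|\ls N^{-1}\|\varphi\|_{(m_0)} .
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:KIE}]
We show that, with high probability, \eqref{S1}--\eqref{S3} still hold at time $\theta$.

\paragraph{Control of speeds and distances:}
The speeds are bounded by Lemma \ref{lem:closest}. Suppose that two ions are at distance $e^{-3\Lambda}$ at time $\theta$. At the preceding multiple of $\Lambda^{-2}e^{-3\Lambda}$, their distance was at most $5e^{-3\Lambda}$. By \eqref{dom}, this event has probability at most $C\Lambda^2e^{3\Lambda}\cdot e^\Lambda N^2e^{-6\Lambda}$, so it is negligible.

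\paragraph{Control of the long waves:}
Apply \eqref{linearise} to $\varphi=e^{-ik\cdot x}$, for all $|k|\le N$ and all $t\in N^{-10}\mathbb N\cap[0,T]$. The functions $\phi^{t,\varphi}_\e(0)$ are deterministic, so Bernstein's inequality applies at time zero, after truncation to $|v|\le\Lambda^2$. Outside an event of probability $N^C\exp(-c\Lambda^{1/4})$, we obtain
\[
|\hat\nu(t,k)|\le C\la k\ra^{m_0}\Lambda^{1/8}N^{-1/2}
\]
for all such $k$ and all such $t\le\theta$. For $|k|>N$ we use $|\hat\nu|\le2$. Since $m=m_0+2$ and the speeds are at most $2\Lambda^2$, it follows that
\[
\|\nu(\theta)\|_{H^{-m}}\le C\Lambda^{1/8}N^{-1/2}.
\]

\paragraph{Control of the density:}
Let $b=\nabla_v\log f$. Then $\int fb\di v=0$, so \eqref{A} and \eqref{Nred} give $|A(\theta)|\le N\int_0^\theta|\mc B_b(\zeta)|+C$. Let $\ell$ be a dyadic number comparable to $\Lambda^{-1/(8(m+1))}$. We split $\e^2\mc B_b$ into three parts.

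For the long range part we use \eqref{S2} and $\|K-K_\ell\|_{W^{m+2,1}}\le C\ell^{-m-1}$:
\[
N|\la J_b,(K-K_\ell)*\nu\ra|\le CN\|J_b\|_{H^{-5/4}}\,\ell^{-m-1}\|\nu\|_{H^{-m}}\le C\Lambda^{7/8}.
\]

For the intermediate part we apply Lemma \ref{lem:typ}(d) to $h=\frac12(b-b')\cdot(K_\ell-K_{\ell_1})(x-x')$. Since $\int(1+|b|^2)f\di v\le C$, we have $\|h\|_2\le C\sqrt{\log N}$ and, by Young's inequality, $\|h\|_{\rm op}\le C\|K_\ell-K_{\ell_1}\|_{L^1}\le C\ell$. Its other two norms are $\ls1$. Hence
\[
N|\la J_b,(K_\ell-K_{\ell_1})*\nu\ra|\le C\big(\sqrt{\Lambda\log N}+\ell\Lambda\big).
\]

For the electron part, interpolation between \eqref{counts} and \eqref{S2} gives $\|\nu\|_{H^{-7/4}}\le C\delta_N\Lambda^{-1/(8m)}$. By \eqref{Rmap},
\[
N|\la J_b,K*(nR\nu)\ra|\le CN\e^{-2}\|J_b\|_{H^{-5/4}}\|\nu\|_{H^{-7/4}}\le C\e^{-2}\ell\Lambda .
\]

Thus $|A(\theta)|\le C\e^{-4}\ell\Lambda$. By \eqref{scaling} and \eqref{params}, $\e^{-4}\le\Lambda^{1/(10(m+1))}$. Hence $|A(\theta)|\le\Lambda/2$ for large $N$.

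\paragraph{End of the proof:}
Let $\mc G_N$ be the complement of all the events discarded so far. It is invariant under permutations, and its probability is at least $1-N^C\exp(-c\Lambda^{1/4})\ge1-\exp(-N^\gamma)$. On $\mc G_N$ the strict inequalities \eqref{S1}--\eqref{S3} hold at time $\theta$, so $\theta=T$. The bound in $W_1$ follows from Lemma \ref{lem:typ}(a) and Proposition \ref{prop:QN}.

Since the flow preserves volume,
\begin{equation}\label{entropy}
\int F_N(t)\log\frac{F_N(t)}{f(t)^{\otimes N}}=\EE_*A(t)-\log\PP(\mc G_N)\le\Lambda+1 .
\end{equation}
By superadditivity of relative entropy, the entropy of $F_{N,k}$ relative to $f^{\otimes k}$ is at most $2k(\Lambda+1)/N$. Pinsker's inequality gives the bound on the marginals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
By \eqref{linearise} and the convergence in Lemma \ref{lem:dual},
\[
\sqrt N\la\zeta(t_j),\varphi_j\ra-\sqrt N\la\zeta(0),\phi^{t_j,\varphi_j}(0)\ra\to0
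\]
in probability. The classical central limit theorem applies to the second term. Conditioning on $\mc G_N$ does not affect the limit.
\end{proof}

\section{Collisional correction: proof of Theorem \ref{thm:LB}}\label{sec:LB}

Fix $t\le T_1$. All norms in time are taken over $[0,t]$. Let $\phi_\e$ be either $\phi_\e^{t,\varphi}$ or $\log f$. It converges in $C([0,t];\mc T)$ to a limit $\phi_0$, which is $\phi^{t,\varphi}$ or $\log g$ respectively. Put $b=\nabla_v\phi_\e$ and $b_0=\nabla_v\phi_0$.

The variable $\la\zeta(0),\phi_\e(0)\ra$ is centred, so its mean conditional on $\mc G_N$ is smaller than any power of $N$. By \eqref{duhamel}, \eqref{A} and \eqref{entropy}, both assertions of the theorem reduce to
\begin{equation}\label{goal}
N\e^3\,\EE_*\int_0^t\mc N[b]\di s\longrightarrow\int_0^t\la Q(g),\phi_0\ra\di s .
\end{equation}

\subsection{Dressed particles}

For $z=(x,v)$, let $\zeta_z$ be the linearised evolution of $\delta_z$, defined by $\la\zeta_z(s),\varphi\ra=\phi_\e^{s,\varphi}(0,z)$. Let $(X,V)(s)$ be the characteristic of $E$ starting from $z$.

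Let $P$ and $a$ be given by \eqref{P}, for the background $(f,U_\e)$ and $t_0=0$. Let $T_{ba}$ be the vector of operators whose kernels are $b_j(t,x,v(w))\,a(t,s,x,w)$, $j=1,2$. The formula
\[
P^{-1}\psi=Y+P^{-1}(1-n+T_a)Y,\qquad Y=(1-\e^2\Delta)^{-1}\psi,
\]
extends $P^{-1}$ to a uniformly bounded map from $L^2H_\e^{-5/4}$ to $L^2H_\e^{3/4}$. Approximate $\delta_z$ by smooth probability densities, for which the linearised evolution is given by \eqref{lin}. In the limit we find
\begin{equation}\label{dressed}
\int\zeta_z\di v=\delta_X+T_au_z,\qquad\int b\,\zeta_z\di v=b(X,V)\delta_X+T_{ba}u_z,\qquad u_z=P^{-1}\delta_X=R\int\zeta_z\di v .
\end{equation}
Write $u_z=(1-\e^2\Delta)^{-1}\delta_X+y_z$. Since $\|\delta_X\|_{H_\e^{-5/4}}\le C/\e$, Lemma \ref{lem:P} gives
\begin{equation}\label{dressedbound}
\|\e u_z\|_{L^2H_\e^{3/4}}+\|\e y_z\|_{L^2H_\e^{11/4}}\le C,\qquad\text{uniformly in }z .
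\end{equation}

\begin{lem}[Superposition]\label{lem:super}
We have
\[
N\,\EE_*\int_0^t\mc N[b]\di s=-\int\!\!\int_0^t\Big(b(X,V)\cdot\nabla y_z(X)+\la T_{ba}u_z,\nabla u_z\ra\Big)\di s\ g_0(z)\di z+O(\e^{-2}).
\]
\end{lem}

\begin{proof}
Let $\bar\zeta=\int\zeta_z\,g_0(z)\di z$. It solves \eqref{lin} with datum $g_0$, so it is bounded in $\mc S$. Put
\[
\zeta^{\rm lin}=\frac1N\sum_i\big(\zeta_{Z_i(0)}-\bar\zeta\big).
\]
Let $\Delta_N$ denote either $\int(\zeta-\zeta^{\rm lin})\di v$ or $\int b(\zeta-\zeta^{\rm lin})\di v$.

Apply \eqref{linearise} at time $s$ to $e^{-ik\cdot x}$ and to $b(s)e^{-ik\cdot x}$. On the negligible part of $\mc G_N$ where \eqref{linearise} fails, its left hand side is still $\ls\la k\ra^{m_0}$. Therefore $\EE_*\|\Delta_N\|^2_{L^2H^{-m}}\ls N^{-2}$. By Lemma \ref{lem:typ}(a), independence and \eqref{dressedbound}, we also have $\EE_*\|\Delta_N\|^2_{L^2H^{-5/4}}\ls N^{-1}$. Interpolation gives
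\[
\EE_*\|\Delta_N\|^2_{L^2H^{-3/2}}\ls N^{-1-1/(4m)} .
\]
Since $\kappa=\kappa_0/m$, this gain beats the powers of $\Lambda$. By \eqref{Bbound} and \eqref{Rmap}, we may thus replace $\zeta$ by $\zeta^{\rm lin}$ in $N\EE_*\int\mc B_b(\zeta)$ and in $N\EE_*\int\|R\nu\|_{L^2}^2$, with an error $o(1)$. We may then remove the conditioning, because the second moments of the resulting variables are at most $N^C$.

Now take expectations in \eqref{Nred}. By \eqref{duhamel}, \eqref{S3} and Lemma \ref{lem:el}, its terms are at most $N^C$ on $\mc G_N$, so the negligible event does not matter. By Lemma \ref{lem:el}, independence and \eqref{dressedbound}, the term containing $u_2$ is at most
\[
C\int\|u_z\|_{L^2L^2}^2\,g_0\di z+o(1)=O(\e^{-2}).
\]
Again by independence,
\[
N\,\EE\,\mc B_b(\zeta^{\rm lin})=\int\mc B_b(\zeta_z)\,g_0\di z-\mc B_b(\bar\zeta),\qquad\mc B_b(\bar\zeta)=O(\e^{-2}).
\]

Insert \eqref{dressed} into $\mc B_b(\zeta_z)$. The direct interaction of $\delta_X$ with itself vanishes, because $(K-K_{\ell_1})(0)=0$. In the other terms we replace $K-K_{\ell_1}$ by $K$. Since $|\hat K_{\ell_1}(k)|\le C\min(\ell_1,1/|k|)$, convolution by $K_{\ell_1}$ gains half a derivative with norm at most $C\ell_1^{1/2}$. So this replacement costs at most $C\la v\ra^2\e^{-6}\ell_1^{1/2}\le C\la v\ra^2$ after integration in time.

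Finally, $\delta_X+T_au_z-nu_z=-\e^2\Delta u_z$. The resulting expression is therefore
\[
-b(X,V)\cdot\nabla\big(u_z+\e^{-2}G(\cdot-X)\big)(X)-\la T_{ba}u_z,\nabla u_z\ra .
\]
The function $(1-\e^2\Delta)^{-1}\delta_X+\e^{-2}G(\cdot-X)$ is $C^1$ and even about $X$. Its gradient vanishes at $X$, and the lemma follows.
\end{proof}

\subsection{The screening cloud}

Fix $z$. As $\e\to0$, $(X,V)$ converges uniformly to a characteristic $(X_0,V_0)$ of \eqref{KIE}. For a symbol $p(t,\xi)$, define
\[
[p]_\e(t,x)=\e\sum_kp(t,\e k)\,e^{ik\cdot(x-X(t))}.
\]
Thus $\e\delta_X=[1]_\e$. The value given to $p$ at $\xi=0$ has no effect on any limit below. The square of $\|[p]_\e\|_{H^\sigma_\e}$ is a Riemann sum for $(2\pi)^{-2}\int\la\xi\ra^{2\sigma}|p|^2\di\xi$.

\begin{lem}\label{lem:packet}
Let $p$ be continuous for $\xi\ne0$, with $|p|\le C\la\xi\ra^{-2}$. Let $a^\e$ be kernels which converge in $\mc S$, uniformly in $(t,s)$, to a continuous kernel $a^0$. Put
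\[
\sigma(t,\xi)=\int_0^\infty e^{is\xi\cdot V_0(t)}\,i\xi\cdot\hat a^0(t,t,X_0(t),s\xi)\di s .
\]
Then $T_{a^\e}[p]_\e-[\sigma p]_\e$ and $n[p]_\e-[\rho_g(t,X_0)p]_\e$ tend to zero in $L^2H_\e^{3/4}$.
\end{lem}

\begin{proof}
The symbol $\sigma$ is bounded, and the operators are uniformly bounded. So we may assume that $p$ has compact support in $\xi\ne0$. For the same reason we may truncate the Fourier series in $x$ of $a^\e$ and of $n$, and treat one mode $e^{il\cdot x}$ at a time.

Multiplication by $e^{il\cdot x}$ replaces a symbol $p$ by $e^{il\cdot X}p(\xi-\e l)$, which converges uniformly to $e^{il\cdot X_0}p$. It remains to consider a kernel independent of $x$. In that case $T_{a^\e}[p]_\e=[p^\e]_\e$, where
\[
p^\e(t,\xi)=\int_0^{t/\e}p(t-\e s,\xi)\,e^{i\xi\cdot(X(t)-X(t-\e s))/\e}\,i\xi\cdot\hat a^\e(t,t-\e s,s\xi)\di s .
\]
These symbols are uniformly bounded. By dominated convergence they tend to $\sigma p$, uniformly in $\xi$, for each $t>0$.
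\end{proof}

Let $\sigma$ and $\sigma_b$ be the symbols associated in this way with $T_a$ and $T_{ba}$. On the diagonal $s=t$, the limiting kernels are $\nabla_vg$ and $b_{0,j}\nabla_vg$. Evaluating at $(t,X_0(t))$, we find
\[
|\xi|^2+\rho_g-\sigma(\xi)=\mc D(\xi,V_0).
\]
Both symbols are conjugated when $\xi$ is replaced by $-\xi$. By the Plemelj formula,
\begin{equation}\label{Im}
\begin{aligned}
\operatorname{Im}\sigma&=\pi\int\xi\cdot\nabla g(w)\,\delta(\xi\cdot(w-V_0))\di w,\\
\operatorname{Im}\sigma_b&=\pi\int b_0(w)\,\xi\cdot\nabla g(w)\,\delta(\xi\cdot(w-V_0))\di w .
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:LB}]
By \eqref{Penrose}, Lemma \ref{lem:packet} applies to $p=1/\mc D$. It shows that $P[1/\mc D]_\e-\e\delta_X\to0$ in $L^2H_\e^{3/4}$. Lemma \ref{lem:P} then gives
\begin{equation}\label{cloud}
\e u_z-[1/\mc D]_\e=\e y_z-\big[1/\mc D-\la\xi\ra^{-2}\big]_\e\longrightarrow0\qquad\text{in }L^2H_\e^{11/4}.
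\end{equation}

We first compute the force of the cloud on its own ion. We have $\e^2\|\nabla\psi\|_\infty\le C\|\psi\|_{H_\e^{11/4}}$ and $1/\mc D-\la\xi\ra^{-2}=O(\la\xi\ra^{-4})$. So \eqref{cloud} gives, in $L^1(0,t)$,
\[
-\e^3\nabla y_z(X)\longrightarrow-\frac1{4\pi^2}\int i\xi\Big(\frac1{\mc D}-\frac1{\la\xi\ra^2}\Big)\di\xi=\frac1{4\pi^2}\int\frac{\xi\operatorname{Im}\sigma}{|\mc D|^2}\di\xi .
\]

For the other term, the pairing $\la\psi_1,\e\nabla\psi_2\ra$ is uniformly bounded on $H_\e^{3/4}$. By \eqref{cloud}, Lemma \ref{lem:packet} and Parseval's identity, again in $L^1(0,t)$,
\[
-\e^3\la T_{ba}u_z,\nabla u_z\ra\longrightarrow\frac1{4\pi^2}\int\frac{i\xi\cdot\sigma_b}{|\mc D|^2}\di\xi=-\frac1{4\pi^2}\int\frac{\xi\cdot\operatorname{Im}\sigma_b}{|\mc D|^2}\di\xi .
\]

Multiply the first limit by $b_0(V_0)$ and add the second. By \eqref{Im}, the result is
\[
\int\big(b_0(V_0)-b_0(w)\big)\cdot B(V_0,w)\nabla g(w)\di w,
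\]
evaluated at $(s,X_0(s))$. By \eqref{dressedbound}, the time integrals of the quantities involved are at most $C\la v\ra^2$, uniformly in $\e$. We may therefore multiply the identity of Lemma \ref{lem:super} by $\e^3$ and pass to the limit under the integral in $z$. The map $z\mapsto(X_0,V_0)(s)$ transports $g_0$ to $g(s)$. By \eqref{Qweak}, this gives \eqref{goal} and completes the proof.
\end{proof}

\end{document}
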